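\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\head}[1]{\bigskip\begin{center}\textbf{#1}\end{center}}
\newcommand{\stmt}[2]{\medskip\textbf{#1}\ \ \textsl{#2}\par\medskip}
\newcommand{\ee}{\hfill$\Box$}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

{\footnotesize\noindent Running head: $L$-functions of prime conductor

\noindent Math.\ Subj.\ Class.\ (2020): 11M38, 11G20, 11R29\par}

\vspace{1.5cm}

\begin{center}
{\Large Chowla's conjecture and simplicity of zeros\\[2mm]
for prime conductors over function fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{Introduction}

\noindent In 1965, Chowla \cite{Chowla} conjectured that the $L$-function of a
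quadratic Dirichlet character does not vanish at $s=1/2$. One also expects all
zeros of such a function to be simple. Both statements are open even for prime
conductors. There, non-vanishing is known for infinitely many characters
(Jutila \cite{Jutila}), and indeed for more than nine percent of them
(Baluyot--Pratt \cite{BP}).

The same questions make sense for $A=\F_q[T]$, where $q$ is a power of a prime
$p$. For a non-trivial Dirichlet character $\chi$ of $A$, the series
$$ L(u,\chi)=\sum_{f\ \mathrm{monic}}\chi(f)\,u^{\deg f} $$
is a polynomial in $u=q^{-s}$, and the central point is $u=q^{-1/2}$. If $q$ is
odd and $D$ is monic and squarefree, let $\chi_D=(\frac{\cdot}{D})$ be the Jacobi
symbol. On average over $D$, most central values are non-zero and most zeros are
simple (Bui--Florea \cite{BF}). However, W.~Li \cite{Li} discovered that the
analogue of Chowla's conjecture is false, and Donepudi and Li \cite{DL} found
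counterexamples among characters of higher order.

This leaves the case of a prime conductor $P$. Moments of the central values in
this family were computed by Andrade--Keating \cite{AK} and Andrade--Bae--Jung
\cite{ABJ}. The closest earlier result is due to Ellenberg, Li and Shusterman
\cite{ELS}, and rests on reduction modulo $2$. For $n=\deg P$, one has
$$ L(u,\chi_P)\equiv\frac{1-u^n}{1-u}\pmod 2. $$
This gives non-vanishing at the centre if $4\nmid n$, and simplicity of the zeros
if $n$ is odd. If $4\mid n$, the congruence allows a central zero, and if $n$ is a
power of $2$, it does not separate any two zeros. In this note we settle both
questions for all primes, with no restriction on the degree or on the size of
the field.

\stmt{Theorem 1.}{Let $q$ be odd and let $P$ be a monic irreducible polynomial
in $\F_q[T]$. Then all zeros of $L(u,\chi_P)$ are simple, and
$L(\pm q^{-1/2},\chi_P)\neq0$.}

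\stmt{Theorem 2.}{Let $q$ be arbitrary and let $\ell\neq p$ be a prime. Let
$\chi\neq1$ be a primitive Dirichlet character of $\ell$-power order and of
conductor $M$. Let $\alpha^{-1}$ be a zero of $L(u,\chi)$, and $\lambda$ a prime
above $\ell$ in $\Q(\chi,\alpha)$. Then the multiplicity of this zero is at most
$$ \#\{P\mid M \text{ monic irreducible}\ :\
   \alpha^{\deg P}\equiv1 \bmod\lambda\}. $$
In particular, if $M$ is prime, then all zeros of $L(u,\chi)$ are simple.}

\stmt{Corollary 1.}{Let $\chi$ have prime conductor $P$ and prime power order
$m$, and suppose that $p$ has odd multiplicative order modulo $m$. If $q$ is a
square or $\deg P$ is odd, then $L(q^{-1/2},\chi)\neq0$.}

\stmt{Corollary 2.}{Let $q\equiv3\bmod4$, and let $D$ be monic, squarefree and
non-constant. The order of $L(u,\chi_D)$ at $u=q^{-1/2}$ is at most the number of
prime factors of $D$ of even degree. If there is at most one such factor, then
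$L(q^{-1/2},\chi_D)\neq0$.}

Using the symbol $(\frac{P}{\cdot})$ in theorem 1 would at most replace $u$ by
$-u$, so the result holds in either convention. We will see that both parts of
theorem 1 can fail for a product of two primes, and that the condition on the
order of $p$ cannot be dropped from corollary 1.

The proofs are short. The congruence above records the characteristic polynomial
of Frobenius modulo $2$, whereas we use the number of its Jordan blocks. For a
prime conductor there is only one block for each eigenvalue. Since Frobenius is
semisimple in characteristic zero, a multiple zero would produce at least two.
Both ingredients have classical origins. The first is a form of E.~Artin's genus
theory \cite{Artin}, by which a prime discriminant has a cyclic $2$-class group.
The second, bounding a rank by an eigenspace modulo a prime, is the principle of
descent.

For $\chi_P$, the prime $2$ plays a special role in this argument. Modulo other
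primes there can be arbitrarily many blocks, even over a fixed field.

\stmt{Theorem 3.}{Let $\ell\geq5$ be a prime. For a set of primes $q$ of positive
density, there exists $a\in\F_q$ such that for all $m\geq1$, the polynomial
$P_m=T^{3^m}-a$ is irreducible and the class group of $\F_q[T,\sqrt{P_m}]$ has
$\ell$-rank at least $m$.}

Large $\ell$-ranks over a fixed field are known for discriminants with many
prime factors, see Setayesh--Tsimerman \cite{ST}. Frobenius eigenvalues in
towers like the one in theorem 3 were studied by Asvin~G \cite{Asvin}. We do not
know whether prime discriminants have unbounded $\ell$-rank for {\sl every}
odd~$q$. Our method also says nothing about Chowla's original conjecture
over~$\Q$.

The note is arranged as follows. Section 1 collects the standard facts that we
need. In section 2 we prove theorem 1 by means of the two-torsion of the
Jacobian, and in section 3 we prove theorem 2 by means of \'etale cohomology.
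Section 4 contains the examples and the proof of theorem 3, and the corollaries
are deduced in section 5.

\head{1. Notations -- The Frobenius endomorphism}

(1.1) Let $\chi\neq1$ be a primitive character of conductor $M$, whose order $m$
is prime to $p$. Then $M$ is squarefree. By class field theory, $\chi$ defines a
geometrically connected cyclic cover $C\to\PP^1$ over $\F_q$, with group $G$ of
order $m$. The finite primes that ramify are exactly those dividing $M$. The
place at infinity splits completely if $\chi$ is trivial on $\F_q^*$, in which
case we put $\delta=1$. Otherwise it ramifies, and we put $\delta=0$ (Rosen
\cite{Rosen}, chapter 12). A bar will denote base change to $\overline{\F}_q$.
For a prime $\ell\neq p$, we have
\begin{equation*}
 L(u,\chi)=(1-u)^\delta\det(1-uF\mid V_\chi),\tag{1.1.1}
\end{equation*}
where $F$ is the geometric Frobenius and $V_\chi$ is the eigenspace in
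$H^1(\overline C,\overline{\Q}_\ell)$ of the faithful character of $G$
corresponding to $\chi$. For $\chi=\chi_D$, the curve $C$ is given by
$y^2=(-1)^{\deg D}D$.

\medskip

(1.2) Let $J$ be the Jacobian of $C$, and $g$ its dimension. We also write $F$
for the Frobenius endomorphism of $J$. Its action on
$V_\ell J=T_\ell J\otimes\Q_\ell$ is the transpose of that on
$H^1(\overline C,\Q_\ell)$. We use the following results of Weil
({\sl cf.}\ \cite{Mumford}, \S\S19--21).

\smallskip

(a) {\sl The minimal polynomial of $F$ has no multiple roots.} Indeed, $F$ lies
in the centre of the semisimple algebra $\End_{\F_q}(J)\otimes\Q$, and this
centre is a product of number fields.

\smallskip

(b) {\sl The characteristic polynomial of $F$ lies in $\Z[X]$, and has the form
$\prod_{i=1}^g(X-\alpha_i)(X-q/\alpha_i)$ with $|\alpha_i|=\sqrt q$.} In
particular, each of $\sqrt q$ and $-\sqrt q$ occurs as a root with even
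multiplicity.

\medskip

(1.3) Let $R$ be the set of roots of $M$ in $\overline{\F}_q$. Frobenius permutes
$R$, with one cycle for each prime factor of $M$. For any field $k$, we
therefore have an isomorphism
\begin{equation*}
 k^R\cong\bigoplus_{P\mid M}k[X]/(X^{\deg P}-1),\tag{1.3.1}
\end{equation*}
under which $F$ acts as multiplication by $X$.

\head{2. Proof of theorem 1}

(2.1) Take $\chi=\chi_P$ and $n=\deg P$. If $n\leq2$, then $g=0$ and there is
nothing to prove, so let $n\geq3$. Let $W\subset\F_2^R$ consist of the vectors
with coordinate sum zero. The two-torsion of a hyperelliptic Jacobian is
generated by differences of Weierstra{\ss} points, and this gives the usual
Galois-equivariant isomorphisms
$$ J[2]\cong W\quad(n\text{ odd}),\qquad
   J[2]\cong W/\langle(1,\dots,1)\rangle\quad(n\text{ even}). $$
By (1.3.1), $\F_2^R$ is a cyclic module over the principal ideal domain
$\F_2[X]$. Hence so are all of its subquotients, and $J[2]$ has a basis of the
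form $w,Fw,\dots,F^{2g-1}w$.

Lift $w$ to $v\in T_2J$. By Nakayama's lemma, $v,Fv,\dots,F^{2g-1}v$ is a
$\Z_2$-basis of $T_2J$. Thus the minimal polynomial of $F$ has degree $2g$, and
equals the characteristic polynomial. By (1.2)(a), the $2g$ eigenvalues of $F$
are distinct. By (1.2)(b), none of them can then be $\pm\sqrt q$. None of them
is $1$ either, so the theorem follows from (1.1.1). \ee

\medskip

(2.2) {\sl Remark.} \ If $r$ is coprime to $n$, then $P$ remains irreducible over
$\F_{q^r}$. Applying the above over that field, we see that no quotient of two
different eigenvalues is an $r$-th root of unity.

\head{3. Proof of theorem 2}

(3.1) Let $\chi$ be as in theorem 2. Let $K$ be the completion, at a prime above
$\ell$, of a number field containing the values of $\chi$. Write $\mathcal O$ for
its ring of integers, $\varpi$ for a uniformizer and $k$ for its residue field.
Put $U=\operatorname{Spec}A[1/M]$. Let $\cL$ be the lisse $\mathcal O$-sheaf of
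rank one on $U$ on which the geometric Frobenius at a prime $Q\nmid M$ acts by
$\chi(Q)$, and put
$$ H=H^1_c(\overline U,\cL). $$
This is a finitely generated $\mathcal O$-module. Since $U$ is affine and
$\cL\otimes K$ is geometrically non-trivial, the groups $H^0_c$ and $H^2_c$ of
$\cL\otimes K$ vanish. Grothendieck's formula (\cite{Milne}, VI.13) gives
$$ L(u,\chi)=\det(1-uF\mid H\otimes K). $$

\stmt{(3.2) Proposition.}{The module $H$ is free, $F$ acts semisimply on
$H\otimes K$, and there is an $F$-equivariant injection
$H/\varpi H\hookrightarrow k^R$.}

\noindent{\sl Proof.} \ Roots of unity of $\ell$-power order are congruent to $1$
modulo $\varpi$. Hence $\cL/\varpi\cL$ is the constant sheaf $k$ on $U$.
Multiplication by $\varpi$ gives an $F$-equivariant exact sequence
$$ 0=H^0_c(\overline U,k)\longrightarrow H\xrightarrow{\ \varpi\ }H
   \longrightarrow H^1_c(\overline U,k). $$
So $H$ is free, and $H/\varpi H$ injects into $H^1_c(\overline U,k)$. Now
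$\overline U$ is the complement of $R$ in the affine line, for which
$H^0_c=H^1_c=0$. The excision sequence therefore identifies
$H^1_c(\overline U,k)$ with $H^0(R,k)=k^R$.

Next, let $j:U\to\PP^1$ be the inclusion. The stalk of $j_*(\cL\otimes K)$ is
zero at every ramified place. Comparing $j_!$ with $j_*$, we get an exact
sequence
$$ 0\longrightarrow K^\delta\longrightarrow H\otimes K\longrightarrow
   H^1(\overline{\PP}^1,j_*(\cL\otimes K))\longrightarrow0, $$
in which $K^\delta$ is the stalk at infinity and has trivial $F$-action. After
extension of scalars, the right-hand term is $V_\chi$. By (1.2), $F$ is
semisimple on it and does not have the eigenvalue $1$. Hence the sequence splits
as a sequence of $K[F]$-modules, and $F$ is semisimple on $H\otimes K$. \ee

\medskip

(3.3) Take $K=\Q(\chi,\alpha)_\lambda$, and let $r$ be the multiplicity of the
zero $\alpha^{-1}$. By semisimplicity, $H'=\ker(F-\alpha\mid H)$ is free of rank
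$r$. The quotient $H/H'$ is isomorphic to $(F-\alpha)H$, so it is torsion-free.
We obtain injections
$$ H'/\varpi H'\hookrightarrow H/\varpi H\hookrightarrow k^R. $$
Thus the eigenspace of $F$ in $k^R$ for the eigenvalue $\alpha\bmod\varpi$ has
dimension at least $r$. In (1.3.1), the summand belonging to $P$ contributes a
line to this eigenspace if $\alpha^{\deg P}\equiv1\bmod\varpi$, and contributes
nothing otherwise. This proves theorem 2. \ee

\head{4. Construction of special conductors}

(4.1) {\sl A product of two primes.} \ As in \cite{Li} and \cite{DL}, central
zeros will come from supersingular elliptic curves. For every square $q$, there
is an elliptic curve $E$ over $\F_q$ whose Frobenius is multiplication by
$\sqrt q$. Its endomorphism algebra $\mathbf D$ is the quaternion algebra over
$\Q$ ramified exactly at $p$ and $\infty$ (Waterhouse \cite{Waterhouse},
chapter 4).

Let $q$ be an odd square. Then $E(\F_q)=E[\sqrt q-1]$ contains $E[2]$, so we can
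choose $Q\in E(\F_q)\setminus2E(\F_q)$. The quotient of $E$ by the involution
$x\mapsto Q-x$ is $\PP^1$, and we place the image of the rational fibre
$\{0,Q\}$ at infinity. The ramification points are the four solutions of $2x=Q$.
Frobenius translates them by a non-zero element of $E[2]$, so they form two
orbits of length two. Hence $E$ has an equation $y^2=D$, where $D$ is a product
of two distinct monic irreducible quadratics, and
$$ L(u,\chi_D)=(1-u)(1-\sqrt q\,u)^2. $$
So theorem 1 fails for $D$, and the bound of theorem 2 is attained.

\medskip

(4.2) {\sl A cubic character.} \ Let $p\equiv2\bmod3$ and $q=p^4$. The curve
$E:y^2+y=x^3$ has $p+1$ points over $\F_p$, so its Frobenius over $\F_q$ is
$p^2=\sqrt q$. Let $\rho$ be the automorphism that multiplies the $x$-coordinate
by a primitive cube root of unity. The kernel of $1-\rho$ consists of three
rational points, so we can choose $Q\in E(\F_q)\setminus(1-\rho)E(\F_q)$.

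The map $z\mapsto\rho z+Q$ has order three, and Frobenius permutes its three
fixed points cyclically. The quotient is $\PP^1$, and we place the image of $0$
at infinity. This cover belongs to a cubic Dirichlet character $\chi$ of prime
conductor, with $L(u,\chi)=(1-u)(1-\sqrt q\,u)$. So corollary 1 needs its
hypothesis on the order of $p$.

\medskip

(4.3) {\sl Proof of theorem 3.} \ Let $\omega$ be a primitive complex cube root
of unity. Choose $\pi\in\Z[\omega]$ of prime norm $q$ with
$$ \pi\equiv1\bmod\ell,\qquad\pi\equiv\omega\bmod4,\qquad\pi\equiv2\bmod9. $$
By Chebotarev's theorem, the primes $q$ that arise have positive density. They
satisfy $q\equiv1\bmod4\ell$ and $q\equiv4\bmod9$. Each of the six associates of
$\pi$ is a Frobenius eigenvalue of one of the curves $y^2=x^3-a$ over $\F_q$
(\cite{IR}, chapter 18, \S3). Choose $a$ such that the eigenvalues are $\pi$ and
$\bar\pi$. The number of points $|1-\pi|^2$ is odd, so $a$ is not a cube. Hence
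all $P_m$ are irreducible.

Let $C_m$ be the curve $y^2=P_m(x)$, and $J_m$ its Jacobian. Fix $m\geq0$ and put
$s=3^m$. Let $\eta$ be the quadratic character and $\psi$ a cubic character of
$\F_q^*$, both extended by zero. Write $N$ and $\Tr$ for the norm and the trace
to $\F_q$. Then
$$ \#C_{m+1}(\F_{q^i})-\#C_m(\F_{q^i})=S_i+\overline{S_i},\qquad
   S_i=\sum_{x\in\F_{q^i}}\psi(Nx)\,\eta(N(x^s-a)). $$
By quadratic reciprocity, $\exp\sum_iS_iu^i/i=L(u,\xi)$, where
$\xi(f)=\psi(f(0))\chi_{P_m}(f)$. This is a non-trivial character modulo $TP_m$,
so $L(u,\xi)$ has degree at most $s$.

Let $0<i<s$. Since $q\equiv4\bmod9$, the Sylow $3$-subgroup of $\F_{q^i}^*$ has
order $3^{1+v_3(i)}$, which divides $s$. A generator $\zeta$ of it satisfies
$\zeta^s=1$ and $\psi(N\zeta)\neq1$. The substitution $x\mapsto\zeta x$ shows
that $S_i=0$. Hence $L(u,\xi)=1+c_mu^s$, where
$$ c_m=\sum_{\deg h<s}\xi(P_m+h)
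      =\sum_{z\in\F_{q^s}}\psi(s^{-1}\Tr z-a)\,\eta(Nz). $$
Here we have put $z=h(\theta)$ for a root $\theta$ of $P_m$, so that
$\Tr z=s\,h(0)$.

Let $\tau$ be the Gau{\ss} sum of $\eta$. We have $\tau^2=q$, and the Gau{\ss}
sum of $\eta\circ N$ is $\tau^s$ by the Hasse--Davenport relation. Fourier
inversion gives, for $b\in\F_q$,
$$ \sum_{\Tr z=b}\eta(Nz)=q^{-1}\eta(-b)\,\tau^{s+1}=\eta(b)\,q^{(s-1)/2}. $$
Since $q\equiv1\bmod12$, we have $\eta(s)=1$, and therefore
$$ c_m=q^{(s-1)/2}\sum_{b\in\F_q}\psi(b-a)\,\eta(b)=q^{(s-1)/2}c_0. $$
The case $m=0$ shows that $-c_0$ is $\pi$ or $\bar\pi$.

Let $B_m$ be the identity component of the kernel of the norm map
$J_{m+1}\to J_m$ induced by $(x,y)\mapsto(x^3,y)$. We have found that
$$ \#B_m(\F_q)=|1+c_m|^2=\bigl|1-\pi q^{(s-1)/2}\bigr|^2\equiv0\bmod\ell. $$
Pull-back followed by norm is multiplication by $3$ on $J_m$. So the natural
isogeny $J_m\times B_m\to J_{m+1}$ has $3$-power degree, and it induces an
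isomorphism on the $\ell$-primary parts of the groups of rational points. By
induction, $J_m(\F_q)$ has $\ell$-rank at least $m$. Since $\deg P_m$ is odd,
this group is the class group of $\F_q[T,\sqrt{P_m}]$. \ee

\head{5. Proof of the corollaries}

(5.1) {\sl Proof of corollary 1.} \ Suppose first that $q$ is a square. Let $r$
be the order of $L(u,\chi)$ at $q^{-1/2}$. By theorem 2 we have $r\leq1$, so it
suffices to show that $r$ is even.

Take $C$, $G$ and $J$ as in \S1, and $E$ and $\mathbf D$ as in (4.1). The space
$W=\Hom_{\F_q}(E,J)\otimes\Q$ carries a left action of $G$ and a commuting right
action of $\mathbf D$. By Tate's theorem \cite{Tate},
$$ W\otimes\Q_\ell=\Hom_F(V_\ell E,V_\ell J)
   \cong\ker(F-\sqrt q\mid V_\ell J)^{\oplus2} $$
as $G$-modules. Let $W'$ be the summand of $W$ belonging to the factor
$\Q(\zeta_m)$ of $\Q[G]$, and let $d$ be its dimension over $\Q(\zeta_m)$. Every
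faithful character of $G$ occurs exactly $d$ times in
$W\otimes\overline{\Q}_\ell$. By (1.1.1) and (1.2)(a), we get $d=2r$.

The local degree of $\Q(\zeta_m)$ at a prime above $p$ is the order of $p$ modulo
$m$, which is odd. So the quaternion algebra $\mathbf D\otimes\Q(\zeta_m)$ is
still ramified there, and is a division algebra. As $W'$ is a module over it,
$4$ divides $d$. Hence $r$ is even.

Now let $q$ be arbitrary and $\deg P$ odd. Extending the constants to $\F_{q^2}$
preserves the order of $\chi$ and the irreducibility of $P$, and squares the
inverse zeros. The result follows from the first case. \ee

\medskip

(5.2) {\sl Proof of corollary 2.} \ Let $r$ be the order of $L(u,\chi_D)$ at
$q^{-1/2}$. Since $q$ is not a square and $L(u,\chi_D)\in\Z[u]$, this is also its
order at $-q^{-1/2}$. Apply (3.2) with $K=\Q_2$. Then $H'=\ker(F^2-q\mid H)$ has
rank $2r$, and $H'/2H'$ injects into $\F_2^R$ as in (3.3).

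Since $q\equiv3\bmod4$, the polynomial $(Y+1)^2-q$ is Eisenstein at $2$. So
$\Z_2[X]/(X^2-q)$ is a discrete valuation ring, and $H'$ is free of rank $r$ over
it. With $Y=F-1$, this gives
$$ H'/2H'\cong(\F_2[Y]/Y^2)^r. $$
The subspace $Y\cdot\ker Y^2$ of this module has dimension $r$, and injects into
the corresponding subspace of $\F_2^R$. In (1.3.1), the summand belonging to $P$
contributes a line to the latter if $\deg P$ is even, and nothing if $\deg P$ is
odd. This proves the bound. The last assertion follows because $r$ is even by
(1.2)(b). \ee

\end{document}
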